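\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Law}{\mathrm{Law}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\tent}{t_{\rm ent}}
\newcommand{\tx}{t_{\rm ext}}
\newcommand{\tmix}{t_{\rm mix}}
\newcommand{\tw}{t_{\rm w}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}

\subjclass[2020]{Primary 60K35; Secondary 60J05, 60J80}
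\keywords{Cutoff phenomenon; limit profile; exchange models; Kac's walk; branching random walk}

\begin{document}

\title[Total variation cutoff for mean-field exchange models]{Total variation cutoff and limit profile\\ for mean-field exchange models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Caputo, Quattropani and Sau proved that mean-field exchange models have a cutoff in Wasserstein distance, and left open the case of total variation. We solve this problem for the redistribution model with ${\rm Beta}(\alpha,\alpha)$ splitting, for every $\alpha>0$ and uniformly in the initial condition. The mixing time has a correction of order $n\log\log n$, the window has order $n$, and the profile is expressed through the derivative martingale of a branching random walk. The result covers the flat Kac model, and also Kac's walk on the sphere, where it proves the worst-case cutoff conjectured by Jain and Mizgerd. For an arbitrary redistribution variable, and for all three families of exchange models, we prove a cutoff in the transport distance associated with the supremum norm.
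\end{abstract}

\maketitle

\section{Introduction}

In a stochastic exchange model, particles meet in pairs and share their energies according to a random rule. Classical examples are Kac's model of a homogeneous gas \cite{Kac} and the Kipnis--Marchioro--Presutti model of heat conduction \cite{KMP}. When all pairs are equally likely to meet, a basic question is how many steps the system needs to forget a singular initial condition.

Caputo, Quattropani and Sau \cite{CQS} answered this question for the $1$-Wasserstein distance. They found a cutoff with Gaussian profile at the time when a \emph{typical} fragment of the initial energy reaches the equilibrium scale. They posed the existence and location of a cutoff in total variation as an open problem. Jain and Mizgerd \cite{JM} then treated one case, Kac's walk on the sphere started from a coordinate vector, and showed that to first order the mixing time is governed by the \emph{largest} fragment.

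In this paper we determine the total variation distance up to an additive $o(1)$ throughout the cutoff window, for all Beta redistribution laws and all initial conditions. We also show that the largest fragment produces a second cutoff, in a stronger transport distance, for every model considered in \cite{CQS}.

\subsection{Stochastic exchange models}\label{sec:models}
We use the setting of \cite{CQS}. Let $X\in[0,1]$ be a random variable that has the same law as $1-X$ and satisfies $\P(0<X<1)>0$. Let $\Delta$ be the set of probability vectors on $\{1,\dots,n\}$. Given $\eta_0\in\Delta$, put
\[
\eta_t=\eta_0R_1\cdots R_t\,,
\]
where the $R_k$ are i.i.d.\ matrices. To sample one of them, choose a uniform ordered pair $(x,y)$ of distinct sites and an independent copy of $X$, and replace the block of the identity matrix indexed by $(x,y)$ with
\[
\begin{pmatrix}X&1-X\\X&1-X\end{pmatrix},\qquad
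\begin{pmatrix}X&X\\1-X&1-X\end{pmatrix},\qquad\text{or}\qquad
\begin{pmatrix}X&1-X\\1-X&X\end{pmatrix}.
\]
The three choices define the \emph{stochastic redistribution model} (SRM), the \emph{stochastic equalization model} (SEM) and the \emph{generalized averaging model} (GAM).

By \cite[Proposition 1.1 and Lemma 1.2]{CQS}, $\eta_t$ converges in law to a limit $\eta_\infty$. For the SRM its law $\pi$ is the unique stationary distribution. For the GAM one has $\eta_\infty\equiv1/n$, and for the SEM $\eta_\infty\equiv Y$ with $Y$ random. If $X\sim{\rm Beta}(\alpha,\alpha)$, then $\pi$ is the Dirichlet law with all parameters $\alpha$, and the SEM started from a Dirac mass has $Y\sim{\rm Beta}(\alpha,\alpha(n-1))$.

Let $W_1(\eta_0,t)$ be the infimum of $\E\|\eta_t-\eta_\infty\|_1$ over all couplings, and set
\[
\fh=\E[-2X\log X]\,,\qquad \tent=\frac{n\log n}{2\fh}\,.
\]
The main theorem of \cite{CQS} gives a cutoff for $W_1$ at $\tent$, with window $n\sqrt{\log n}$. In particular \cite[Theorem 1.5 and Lemma 1.3]{CQS}, in all three models,
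\begin{equation}\label{eq:CQS}
W_1(\delta_{x_0},t)\to0\qquad\text{if}\quad\liminf_{n\to\infty}t/\tent>1\,.
\end{equation}

\subsection{Main results}
For the SRM, write
\[
d(\eta_0,t)=\|\Law(\eta_t)-\pi\|_{\TV}\,,\qquad d(t)=\sup_{\eta_0\in\Delta}d(\eta_0,t)\,.
\]
Numbers of steps are always rounded down. For $q>0$ define
\[
\phi(q)=1-2\E[X^q]\,,\qquad \fv=\max_{q>0}\frac{\phi(q)}q\,.
\]
The maximum is attained at a unique point $\fp$, and $2<\fp<3$ (Lemma \ref{lem:const}). The relevant times are
\[
\tx=\frac{n\log n}{2\fv}\,,\qquad
\tmix=\tx-\Big(1+\frac3{2\fp}\Big)\frac{n\log\log n}{2\fv}\,,\qquad
\tw=\frac n{2\fv}\,,
\]
where ``ext'' stands for extremal.

To describe the profile, take $X\sim{\rm Beta}(\alpha,\alpha)$. Start with one pile of size $1$, and let each pile $\zeta$ split independently at rate $1$ into piles of sizes $X|\zeta|$ and $(1-X)|\zeta|$. Let $M_s$ be the largest size at time $s$. For a pile present at time $s$, put
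\begin{equation}\label{eq:V}
V_s(\zeta)=-\fp\,(\log|\zeta|+\fv s)\,.
\end{equation}
The derivative martingale $\sum_\zeta V_k(\zeta)e^{-V_k(\zeta)}$, $k\in\N$, has an almost sure limit $Z>0$. A theorem of A\"id\'ekon \cite{Aid}, recalled in Section \ref{sec:brw}, provides a constant $C_*=C_*(\alpha)>0$ such that for all $z\ge0$
\begin{equation}\label{eq:w}
\lim_{s\to\infty}\P\big(zM_s\le e^{-\fv s}s^{-3/(2\fp)}\big)=w(z):=\E\big[e^{-C_*z^{\fp}Z}\big]\,.
\end{equation}
With $\fc=\alpha\,\fv^{3/(2\fp)}$, set
\[
\Psi(\eta_0,\beta)=1-\prod_xw\big(\fc\, e^{-\beta}\eta_0(x)\big)\,,\qquad
\Psi_*(\beta)=\sup_{n}\sup_{\eta_0\in\Delta}\Psi(\eta_0,\beta)\,.
\]

\begin{theorem}\label{thm:TV}
Fix $\alpha>0$ and consider the SRM with $X\sim{\rm Beta}(\alpha,\alpha)$. For every $\beta\in\R$,
\begin{equation}\label{eq:main}
\lim_{n\to\infty}\ \sup_{\eta_0\in\Delta}\big|d(\eta_0,\tmix+\beta\tw)-\Psi(\eta_0,\beta)\big|=0\,.
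\end{equation}
In particular,
\[
d(\delta_{x_0},\tmix+\beta\tw)\to1-w(\fc\, e^{-\beta})\,,\qquad d(\tmix+\beta\tw)\to\Psi_*(\beta)\,.
\]
Both limits are continuous in $\beta$, tend to $1$ as $\beta\to-\infty$, and tend to $0$ as $\beta\to+\infty$. They coincide for all sufficiently large $\beta$.
\end{theorem}

Kac's walk on the unit sphere of $\R^n$ rotates a uniformly chosen pair of coordinates by a uniform angle. Its squared coordinates form the SRM with $\alpha=1/2$.

\begin{corollary}\label{cor:Kac}
Take $\alpha=1/2$ and fix $\beta\in\R$. After $\tmix+\beta\tw$ steps, the total variation distance between Kac's walk started at $u$ and the uniform measure on the sphere is $\Psi((u(x)^2)_x,\beta)+o(1)$, uniformly in $u$. Thus Kac's walk has a worst-case cutoff at $\tmix$, with window $n$ and profile $\Psi_*$.
\end{corollary}

Total variation is not suitable for the SEM and the GAM, whose limits are singular. A distance that makes sense for all three models is
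\[
U(\eta_0,t)=\inf\E\big[1\wedge n\|\eta_t-\eta_\infty\|_\infty\big]\,,\qquad U(t)=\sup_{\eta_0\in\Delta}U(\eta_0,t)\,,
\]
the infimum being over all couplings. It is small when \emph{every} energy can be matched with its equilibrium counterpart on the scale $1/n$, whereas $W_1$ requires this only on average over the sites.

\begin{theorem}\label{thm:univ}
For every $X$ as in Section \ref{sec:models}, and for all three models, $U(t)$ is non-increasing in $t$, and
\[
\lim_{n\to\infty}U\Big(\tx-\frac3\fv\, n\log\log n\Big)=1\,,\qquad\lim_{n\to\infty}U(\tx)=0\,.
\]
For the SRM one has $d\ge U$, so the first limit also holds for $d$.
\end{theorem}

\subsection{Remarks, related work, and open problems}
For the flat Kac model, also called the Gibbs sampler on the simplex, one has $\alpha=1$ and $\phi(q)=\frac{q-1}{q+1}$. Hence $\fp=1+\sqrt2$, $\fv=3-2\sqrt2$, and
\[
\tmix=\Big(\frac32+\sqrt2\Big)\,n\,\Big(\log n-\frac{3\sqrt2-1}2\log\log n\Big)\,.
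\]
For every $X$ one has $\fv=\phi'(\fp)<\phi'(1)=\fh$, so $\tx$ exceeds $\tent$ by a constant factor. The correction in $\tmix$ has two sources. The term $3/(2\fp)$ is the usual logarithmic correction for branching random walks. The term $1$ appears because the largest energy at equilibrium is about $\log n/(\alpha n)$, and a few piles below this level cannot be detected.

The order $n\log n$ of the total variation mixing time is due to Smith \cite{Smi} on the simplex and to Pillai and Smith \cite{PS} on the sphere. For exchange and averaging dynamics on other graphs, see \cite{CL,YZ}.

The closest work is that of Jain and Mizgerd \cite{JM}. For $\alpha=1/2$ and a Dirac initial condition, they identified $\tx\approx3.8916\,n\log n$. They proved that the distance tends to $1$ at time $(1-\eps)\tx$, and that it is small at time $\tx+Cn$ for large $C$. They conjectured that the upper bound at time $(1+\eps)\tx$ holds from every starting point, and they predicted a lower bound at time $\tx-Cn\log\log n$ for large $C$. Corollary \ref{cor:Kac} proves both statements. It also shows that the transition is over before $\tx$, and gives its location, window and shape.

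Several of our tools come from earlier work. The pile dynamics is taken from \cite{CQS24,CQS} and has its origin in \cite{CDSZ}. The representation of the Beta SRM as a mixture of Gamma laws whose scales follow the SEM is the hidden temperature construction of \cite{DFG,GRT}. Its use for mixing is due to \cite{JM}. That paper also contains, for $\alpha=1/2$, the drift inequality \eqref{eq:drift} for the SEM with the resulting supremum bound, and a $\chi^2$ estimate for small permuted scales like the first step of Lemma \ref{lem:hide}. The second step of that lemma is a truncated second moment argument, as used in the detection of sparse mixtures; see \cite{DJ} for that subject. The main new ingredients are the description of the discrepancy from equilibrium in Proposition \ref{prop:piles}, and the treatment of arbitrary initial conditions through Lemma \ref{lem:linear} and the symmetrization in Section \ref{sec:upper}.

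We leave two questions open. The first is whether the two profiles in Theorem \ref{thm:TV} agree for every $\beta$. The second is whether the SRM has a total variation cutoff at $\tx$ for absolutely continuous laws outside the Beta family. For these we prove only the lower bound.

\subsection{Organization of the paper}
Section \ref{sec:strategy} presents two descriptions of $\eta_t$ and explains how they are combined. Section \ref{sec:tools} contains the estimates we need. The main results are deduced in Section \ref{sec:proofs}.

\section{Pile dynamics, time reversal, and proof strategy}\label{sec:strategy}

Throughout, $\eta_0\in\Delta$ may depend on $n$ in an arbitrary way, so that all asymptotic statements are uniform in $\eta_0$. The constants $c,C>0$ do not depend on $n$ or $\eta_0$. We write ``w.h.p.'' for ``with probability tending to $1$'', and $o_\P,O_\P$ for orders in probability. For $f,g\in\R^n$ we put $\av{f,g}=\sum_xf(x)g(x)$, $\av f=\frac1n\sum_xf(x)$ and $\overline f=f-\av f$. Products and ratios of vectors are taken entrywise.

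\subsection{Free piles}
The \emph{free pile process} started from $\eta_0$ has initial piles of sizes $\eta_0(1),\dots,\eta_0(n)$. Each pile $\zeta$ is independently replaced at rate $1$ by two piles. Their sizes are $X|\zeta|$ and $(1-X)|\zeta|$ for the SRM and the GAM, and both are $X|\zeta|$ for the SEM. Let $A_s$ be the set of piles at time $s$. In all three cases a splitting multiplies the contribution of a pile to $\sum|\zeta|^q$ by $2\E[X^q]$ on average. Therefore
\begin{equation}\label{eq:moment}
\E\Big[\sum_{\zeta\in A_s}|\zeta|^q\Big]=\|\eta_0\|_q^q\,e^{-\phi(q)s}\le e^{-\phi(q)s}\,,\qquad q\ge1\,.
\end{equation}
Let $M_s(\eta_0)$ be the largest size in $A_s$, and $M_s=M_s(\delta_1)$. These are non-increasing in $s$, and
\begin{equation}\label{eq:branch}
M_s(\eta_0)=\max_x\eta_0(x)M_s^{(x)}\,,
\end{equation}
where the $M_s^{(x)}$ are independent copies of $M_s$.

\subsection{The discrepancy from equilibrium}
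We compare $\eta_t$ with a reference process $\xi_t=\xi_0R_1\cdots R_t$ driven by the same matrices. For the SRM we take $\xi_0\sim\pi$, independent of the matrices. For the SEM and the GAM we take $\xi_0\equiv1/n$, so that $\xi_t\equiv1/n$. Define
\[
D_t=\eta_t-\|\eta_t\|_1\,\xi_t\,.
\]
The factor $\|\eta_t\|_1$ equals $1$ except in the SEM. The next proposition, proved in Section \ref{sec:piles}, says that near $\tx$ the vector $D_t$ consists of a few isolated piles and a uniformly negligible remainder.

\begin{proposition}\label{prop:piles}
Consider any of the three models and any $X$. Let $t\sim\tx$, $s=2t/n-n^{-1/4}$, and fix $\delta\in(0,1/4)$. On an extension of the probability space there are a free pile process started from $\eta_0$ and a random vector $L\in\R_+^n$ such that w.h.p.\ $L$ has at most $n^\delta$ nonzero entries, and
\[
\|D_t-L\|_\infty=o_\P(1/n)\,,\qquad\|L\|_\infty=M_s(\eta_0)+o_\P(1/n)\,.
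\]
\end{proposition}

\subsection{Time reversal}
For a nonzero $\theta\in\R_+^n$ and $\xi$ in the interior of $\Delta$, put
\[
T_\theta(\xi)=\frac{\theta\xi}{\av{\theta,\xi}}\in\Delta\,.
\]
We need a pathwise form of the hidden temperature representation, which describes all the rows of $R_1\cdots R_t$ at once.

\begin{proposition}\label{prop:reversal}
Consider the SRM with $X\sim{\rm Beta}(\alpha,\alpha)$, and fix $t$. There are i.i.d.\ copies $P_1,\dots,P_t$ of $R_1$, independent of $\xi_t$, such that almost surely
\begin{equation}\label{eq:rep}
\eta_t=\sum_x\eta_0(x)\,T_{\theta_x}(\xi_t)\,,\qquad
\theta_x=\frac{\omega^x_t}{\av{\omega^x_t}}\,,\qquad
\omega_k^x=\delta_xP_1^\top\cdots P_k^\top\,.
\end{equation}
Here $(\omega^x_k)_{k\le t}$ is an SEM started from $\delta_x$.
\end{proposition}

\begin{proof}
Define $P_k(y,x)=\xi_{k-1}(x)R_k(x,y)/\xi_k(y)$ for all $x,y$. If step $k$ updates the pair $(x,y)$, then $P_k$ is the SRM matrix of this pair with $X$ replaced by
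\[
X'=\frac{\xi_{k-1}(x)}{\xi_{k-1}(x)+\xi_{k-1}(y)}\,.
\]
Condition on the pair. Under the Dirichlet law, $X'$ is ${\rm Beta}(\alpha,\alpha)$ and independent of $(\xi_{k-1}(z))_{z\ne x,y}$. The vector $\xi_k$ is a function of these coordinates and of $X$, and it has law $\pi$ whatever the pair. So $P_k$ has the law of $R_1$ and is independent of $\xi_k$. Since $(P_k,\xi_k)$ is a function of $(\xi_{k-1},R_k)$, induction shows that $P_1,\dots,P_t,\xi_t$ are independent.

By telescoping, $\omega_t^x(y)=(P_t\cdots P_1)(y,x)=\xi_0(x)(R_1\cdots R_t)(x,y)/\xi_t(y)$. Thus row $x$ of $R_1\cdots R_t$ is a probability vector proportional to $\omega^x_t\xi_t$, that is, it equals $T_{\theta_x}(\xi_t)$.
\end{proof}

\subsection{Strategy of proof}
Let $t\sim\tx$ and let $s$ be as in Proposition \ref{prop:piles}. We shall prove, for the Beta SRM and every fixed $\eps\in(0,1/2)$, that
\begin{align}
d(\eta_0,t)&\ge\P\big(\alpha nM_s(\eta_0)>(1+2\eps)\log n\big)-o(1)\,,\label{eq:LB}\\
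d(\eta_0,t)&\le\P\big(\alpha nM_s(\eta_0)>(1-2\eps)\log n\big)+o(1)\,.\label{eq:UB}
\end{align}
Theorem \ref{thm:TV} then follows from \eqref{eq:w} and \eqref{eq:branch}.

For \eqref{eq:LB} it suffices to look at the largest energy. The proof of \eqref{eq:UB} has three parts. First, a change of variables shows that the sum in \eqref{eq:rep} is close in total variation to $T_\theta(\xi_t)$, where $\theta=\sum_x\eta_0(x)\theta_x$. This is a normalized vector of independent Gamma variables with scales $\theta$. Second, although $\eta_0$ has no symmetry, $\theta$ is close in $\ell_2$ to a vector that is exchangeable outside a set of at most $\sqrt n$ sites. Third, we show that randomly permuted scales cannot be detected unless they produce a value above $(1-\eps)\log n$. Proposition \ref{prop:piles} relates this event to the largest free pile.

\section{Preliminary facts and main tools}\label{sec:tools}

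\subsection{The constants}

\begin{lemma}\label{lem:const}
The function $\phi(q)/q$ has a unique maximizer $\fp$, with $2<\fp<3$ and $\phi'(\fp)=\fv$. Moreover $\phi(q)/q>\phi(2)/2$ for $2<q<3$, and
\begin{equation}\label{eq:const}
\frac{\phi(2)}\fv>\frac74\,,\qquad\frac{\phi(2)}\fv>1+\frac2\fp\,,\qquad\fh>\frac43\,\phi(2)\,.
\end{equation}
\end{lemma}

\begin{proof}
Since $\P(0<X<1)>0$, we have $\phi''<0$, so $q\phi'(q)-\phi(q)$ is strictly decreasing. By symmetry, $\phi(2)/2=\phi(3)/3=\E[X(1-X)]$. Rolle's theorem now gives the assertions preceding \eqref{eq:const}.

For $0<x<1$ we have the elementary bounds
\[
\frac{2(1-x)}{1+x}<-\log x<\frac{1-x}{\sqrt x}\,.
\]
The left one gives
\[
\fh>\E\Big[2X(1-X)\Big(\frac1{1+X}+\frac1{2-X}\Big)\Big]\ge\frac83\,\E[X(1-X)]=\frac43\,\phi(2)\,.
\]
The right one gives $\phi'(2)\le\E[X(1-X)(\sqrt X+\sqrt{1-X})]\le\phi(2)/\sqrt2$. By concavity,
\[
\frac{\phi(2)}\fv=\frac{\fp\,\phi(2)}{\phi(\fp)}\ge\frac{\fp}{1+(\fp-2)/\sqrt2}\,.
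\]
The last expression decreases in $\fp$, and at $\fp=3$ it equals $3(2-\sqrt2)>7/4$. It also exceeds $1+2/\fp$, because
\[
\fp^2-(\fp+2)\Big(1+\frac{\fp-2}{\sqrt2}\Big)=(\fp-2)\Big(\fp+1-\frac{\fp+2}{\sqrt2}\Big)>0\,.\qedhere
\]
\end{proof}

\subsection{The largest free pile}\label{sec:brw}
Consider a supercritical branching random walk in discrete time, with positions $V$. With sums over the first generation, let $W=\sum e^{-V}$ and $\widetilde W=\sum V_+e^{-V}$, and assume
\[
\E W=1,\quad\E\sum Ve^{-V}=0,\quad
\E\Big[\sum V^2e^{-V}+W\log_+^2W+\widetilde W\log_+\widetilde W\Big]<\infty\,.
\]
Let $V_k^{\min}$ be the minimal position in generation $k$. We use the following results. The first is from \cite{AS}. The other two require the walk to be non-lattice; they are Theorem 1.1, Corollary 3.5 and Proposition 1.3 of \cite{Aid}, in the numbering of the arXiv version.
\begin{itemize}
\item[(F1)] Conditionally on survival, $V_k^{\min}/\log k\to3/2$ in probability.
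\item[(F2)] The derivative martingale has an almost sure limit $Z$, positive on survival. There is $C_*>0$ such that $\P(V^{\min}_k\ge\frac32\log k+y)\to\E[\exp(-C_*e^yZ)]$ for all $y\in\R$.
\item[(F3)] For all $k\ge1$ and $y\ge0$, $\P(V_k^{\min}\le\frac32\log k-y)\le C(1+y)e^{-y}$. Moreover, $1-\E[\exp(-C_*e^{-y}Z)]\sim C_*ye^{-y}$ as $y\to\infty$.
\end{itemize}

Fix $h>0$ and observe the free piles of positive size at the times $kh$, with positions \eqref{eq:V}, starting from one unit pile. This walk is supercritical because $2\P(X>0)>1$. The two identities above follow from \eqref{eq:moment} and its derivative at $q=\fp$. The integrability condition holds because in the first generation the positions are bounded below and the number of piles is at most a geometric variable. If $X$ has a Beta law, the walk is non-lattice and survives almost surely.

Put $\mu_s=e^{-\fv s}s^{-3/(2\fp)}$, and note that $\min_\zeta V_s(\zeta)-\frac32\log s=-\fp\log(M_s/\mu_s)$.

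\begin{lemma}\label{lem:max}
For all three models and every $X$,
\begin{equation}\label{eq:rough}
\lim_{s\to\infty}e^{\fv s}\,\E[M_s]=0\,,\qquad\liminf_{s\to\infty}\P\big(M_s\ge e^{-\fv s}/s\big)>0\,.
\end{equation}
For the Beta SRM, \eqref{eq:w} holds locally uniformly in $z$, and
\begin{equation}\label{eq:tail}
\P(zM_s>\mu_s)\le Cz^2\,,\qquad1-w(z)\le Cz^2\,,\qquad z\ge0,\ s\ge1\,.
\end{equation}
\end{lemma}

\begin{proof}
By (F1) and the monotonicity of $M_s$, we have $e^{\fv s}M_s=s^{-3/(2\fp)+o_\P(1)}$ on survival. Otherwise $M_s$ is eventually zero. By \eqref{eq:moment}, $e^{\fv s}M_s$ is bounded in $L^\fp$. Since $3/(2\fp)<1$, this proves \eqref{eq:rough}.

By (F2), the limit in \eqref{eq:w} exists along $h\N$ for each $h=2^{-i}$. It equals $w(z)$ because $\N\subset h\N$. Now $M_s$ is monotone, $\mu_{s+h}/\mu_s\to e^{-\fv h}$, and $w$ is continuous. Letting $i\to\infty$ gives convergence along the reals, and monotonicity in $z$ makes it locally uniform. Finally, \eqref{eq:tail} follows from (F3), since $\fp>2$, $M_s\le M_{\lfloor s\rfloor}$ and $\mu_s\ge c\mu_{\lfloor s\rfloor}$.
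\end{proof}

\begin{lemma}\label{lem:profile}
Consider the Beta SRM. Fix $\beta\in\R$ and $z>0$, and let $s=\frac2n(\tmix+\beta\tw)+o(1)$. Then
\begin{equation}\label{eq:prod}
\P\big(\alpha nM_s(\eta_0)>z\log n\big)=\Psi(\eta_0,\beta+\log z)+o(1)\,.
\end{equation}
Moreover, for all $\eta_0$, $\beta$ and $u\ge0$,
\begin{equation}\label{eq:equi}
0\le\Psi(\eta_0,\beta-u)-\Psi(\eta_0,\beta)\le e^{\fp u}-1\,.
\end{equation}
\end{lemma}

\begin{proof}
The definition of $\tmix$ gives $z_n:=\alpha n\mu_s/(z\log n)\to\fc\,e^{-\beta}/z$. By \eqref{eq:branch}, the probability in \eqref{eq:prod} is
\[
1-\prod_x\P\big(z_n\eta_0(x)M_s\le\mu_s\big)\,.
\]
Fix $\rho>0$. At most $1/\rho$ factors have $\eta_0(x)>\rho$, and to these we apply \eqref{eq:w}. By \eqref{eq:tail}, the product of the other factors is at least $1-C\rho$, and the same is true in the product defining $\Psi$. Letting $\rho\to0$ proves \eqref{eq:prod}.

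Put $k=e^{\fp u}$. Jensen's inequality gives $w(z)^k\le w(e^uz)\le w(z)$ for all $z\ge0$. Then \eqref{eq:equi} follows, since $y-y^k\le k-1$ for $y\in[0,1]$.
\end{proof}

\subsection{Contraction estimates}
In this subsection and the next, $X$ is arbitrary. Let $(N_u)_{u\ge0}$ be an independent Poisson process of rate $n/2$. If the steps are performed at its jump times, each unordered pair is updated at rate $1/(n-1)$. We write $\cL$ for generators in this time scale.

In each model, the two updated entries of $fR_1$ have the form $X_1f(x)+X_2f(y)$ with $X_1,X_2\in\{X,1-X\}$. Hence the sum of their squares has mean
\[
2\E[X^2]\big(f(x)^2+f(y)^2\big)+c\,f(x)f(y)\,,
\]
for a constant $c>0$. If $\av f=0$, then $\sum_{x\ne y}f(x)f(y)\le0$, and we recover a bound from \cite{CQS}:
\begin{equation}\label{eq:L2}
\E\|\overline{fR_1}\|_2^2\le\Big(1-\frac2n\phi(2)\Big)\|f\|_2^2\,.
\end{equation}
The SRM and the GAM preserve the condition $\av f=0$, and the SEM fixes constant vectors. So centering after every step is the same as centering at the end, and \eqref{eq:L2} can be iterated.

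\begin{lemma}\label{lem:Lq}
Fix $q\in(2,3)$. Let $\av f=0$ and $f_u=\overline{fR_1\cdots R_{N_u}}$. In all three models, for all $u\ge0$ and $A\ge1$,
\[
\P\Big(\|f_u\|_q>A\big(e^{-\phi(q)u/q}\|f\|_q+n^{\frac1q-\frac12}e^{-\phi(2)u/2}\|f\|_2\big)\Big)\le\frac CA\,.
\]
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:drift}
\cL\|f\|_q^q\le-\phi(q)\|f\|_q^q+Cn^{1-q/2}\|f\|_2^q\,.
\end{equation}
For real $a,b$ one has $|a+b|^q\le|a|^q+|b|^q+C(|a|^{q-1}|b|+|a||b|^{q-1})$. Summing over pairs, the drift before centering is at most
\[
-\phi(q)\|f\|_q^q+\frac Cn\|f\|_1\|f\|_{q-1}^{q-1}\,.
\]
This has the required form, because $\|f\|_1\le n^{1/2}\|f\|_2$ and $\|f\|_{q-1}^{q-1}\le n^{(3-q)/2}\|f\|_2^{q-1}$.

Centering matters only for the SEM. If $g$ is obtained from $f$ by updating $(x,y)$, then $|\av g|\le(|f(x)|+|f(y)|)/n$ and $\|\overline g\|_2\le2\|f\|_2$. By convexity,
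\[
\|\overline g\|_q^q-\|g\|_q^q\le q\,|\av g|\,\|\overline g\|_{q-1}^{q-1}\le C\,|\av g|\,n^{(3-q)/2}\|f\|_2^{q-1}\,.
\]
Summing the bound on $|\av g|$ against the rates gives $\|f\|_1/n\le n^{-1/2}\|f\|_2$. This proves \eqref{eq:drift}.

Let $\tau$ be the first time $r$ at which $e^{\phi(2)r}\|f_r\|_2^2>A\|f\|_2^2$. By \eqref{eq:L2} the left side is a supermartingale, so $\P(\tau<\infty)\le1/A$. Dynkin's formula for $e^{\phi(q)r}\|f_r\|_q^q$, stopped at $u\wedge\tau$, gives
\[
e^{\phi(q)u}\,\E\big[\|f_u\|_q^q;\tau>u\big]\le\|f\|_q^q+CA^{q/2}n^{1-q/2}\|f\|_2^q\int_0^ue^{(\phi(q)-q\phi(2)/2)r}\,dr\,.
\]
By Lemma \ref{lem:const}, the integral is at most $Ce^{(\phi(q)-q\phi(2)/2)u}$. Markov's inequality bounds the probability in the statement by $A^{-1}+CA^{-q/2}$.
\end{proof}

\begin{lemma}\label{lem:stat}
For the SRM with any $X$, if $\xi\sim\pi$, then
\[
\P\big(n\|\xi\|_\infty>3\log^3n\big)\le C(\log n)^{-3}\,.
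\]
\end{lemma}

\begin{proof}
Let $\psi(z)=e^z-1-z$, $\rho=(\log n)^{-2}$ and $\Theta(\eta)=\frac1n\sum_x\psi(\rho n\eta(x))$. For $z,z'\ge0$,
\[
\psi(Xz)\le X^2\psi(z)\,,\qquad\psi(z+z')=\psi(z)+\psi(z')+(e^z-1)(e^{z'}-1)\,.
\]
On $\Delta$ we have $\frac1n\sum_x(e^{\rho n\eta(x)}-1)=\Theta+\rho$. Hence
\[
\cL\Theta\le-\phi(2)\Theta+\frac{n\,\E[X^2]}{n-1}(\Theta+\rho)^2\le-\phi(2)\Theta+2\Theta^2+2\rho^2\,.
\]
The right side is at most $2\rho^2$ as long as $\Theta\le\phi(2)/2$.

Start from $\eta_0\equiv1/n$, where $\Theta\le\rho^2$, and run until time $u=4\log n/\phi(2)$. By optional stopping, $\Theta$ exceeds $\phi(2)/2$ by time $u$ with probability at most $C\rho^2(1+u)\le C(\log n)^{-3}$. Otherwise $\psi(\rho n\|\eta_{N_u}\|_\infty)\le n$, so $n\|\eta_{N_u}\|_\infty\le2\log^3n$ for large $n$. Finally, $\xi_{N_u}\sim\pi$, and \eqref{eq:L2} gives $n^2\,\E\|\eta_{N_u}-\xi_{N_u}\|_2^2\le2n^{-2}$.
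\end{proof}

\subsection{Proof of Proposition \ref{prop:piles}}\label{sec:piles}
Put $\gamma=\delta/4$. The function $q\mapsto q-\phi(q)/\fv$ and its derivative vanish at $\fp$. So we can fix $q\in(\fp,3)$ with $q-\phi(q)/\fv<\gamma(q-\fp)$. Since $s\sim\fv^{-1}\log n$, this choice and the second inequality in \eqref{eq:const} give, for large $n$,
\begin{equation}\label{eq:small}
n^{q-\gamma(q-\fp)}e^{-\phi(q)s}\le n^{-c}\,,\qquad n^{\frac12+\frac1q}e^{-\phi(2)s/2}\le n^{-c}\,.
\end{equation}

\smallskip\noindent\emph{Step 1: pruning the free process.}
At each integer time $j\in[0,s]$, remove the piles of size less than $b_j=n^{-\gamma}e^{-\fv j}$. Let $\cK_j$ be the set removed at time $j$, and call the piles that remain \emph{active}.

By \eqref{eq:moment}, the mean number of active piles just after the pruning at time $j$ is at most $b_j^{-\fp}e^{-\fp\fv j}\le n^{3\gamma}$. This mean grows by a factor $e$ before the next pruning. So w.h.p.\ there are never more than $n^\delta$ active piles. Using \eqref{eq:moment} again, and $q\fv\ge\phi(q)$,
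\begin{equation}\label{eq:K}
\begin{split}
\E\sum_{\zeta\in\cK_j}|\zeta|^q&\le b_j^{q-\fp}e^{-\fp\fv j}\le n^{-\gamma(q-\fp)}e^{-\phi(q)j}\,,\\
\E\sum_{\zeta\in\cK_j}|\zeta|^2&\le e^{-\phi(2)j}\,.
\end{split}
\end{equation}
In the unpruned process, sum $(n|\zeta|)^q$ over the descendants at time $s$ of all removed piles. By \eqref{eq:moment}, \eqref{eq:K} and \eqref{eq:small}, this sum has mean at most $(s+1)n^{-c}$. Therefore the largest active pile at time $s$ has size $M_s(\eta_0)+o_\P(1/n)$, where the size is $0$ if no pile is active.

\smallskip\noindent\emph{Step 2: piles in the exchange model.}
Run the exchange model with the clock $N$, and put a pile of size $\eta_0(x)$ on each site $x$. When the pair $\{x,y\}$ is updated with matrix $R$, replace each pile $\zeta$ at $x$ by a pile of size $|\zeta|R(x,x)$ at $x$ and a pile of size $|\zeta|R(x,y)$ at $y$. Do the same with $x$ and $y$ exchanged. Prune at integer times as in Step 1.

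Suppose there are $k$ active piles, on distinct sites. Each of them splits alone at rate $(n-k)/(n-1)$, with the same offspring law as a free pile, and afterwards the active piles are still on distinct sites. Updates involving two active piles occur at total rate $\binom k2/(n-1)$. We can thus couple the two pruned processes so that a failure, meaning an unmatched splitting or an update involving two active piles, occurs at rate at most $2k^2/(n-1)$. By Step 1, the probability of a failure before time $s$ is at most $Csn^{2\delta-1}+o(1)=o(1)$.

Let $L(x)$ be the total size of the active piles at $x$ at time $s$, and $K_j(x)$ the total size of the piles removed from $x$ at time $j$. By Step 1, $L$ has the required support size and maximum. If there is no failure, then $\|K_j\|_r^r=\sum_{\zeta\in\cK_j}|\zeta|^r$ for $r=2,q$.

\smallskip\noindent\emph{Step 3: the removed energy.}
Write $R_{j,s}=R_{N_j+1}\cdots R_{N_s}$. By linearity, $\eta_{N_s}=L+\sum_jK_jR_{j,s}$. The vectors $g_j=K_j-\|K_j\|_1\xi_{N_j}$ have zero sum, and
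\[
\overline{g_jR_{j,s}}=K_jR_{j,s}-\|K_jR_{j,s}\|_1\,\xi_{N_s}\,.
\]
For the SRM and the GAM this identity follows from conservation of energy, and for the SEM from $\xi\equiv1/n$. Hence
\begin{equation}\label{eq:decomp}
D_{N_s}=L-\|L\|_1\,\xi_{N_s}+E\,,\qquad E=\sum_j\overline{g_jR_{j,s}}\,.
\end{equation}

There are $O(\log n)$ values of $j$, so w.h.p.\ the following bounds hold for all of them. By Lemma \ref{lem:stat}, $n\|\xi_{N_j}\|_\infty\le3\log^3n$, and then H\"older's inequality gives $\|g_j\|_r\le4(\log n)^3\|K_j\|_r$ for $r=2,q$. By \eqref{eq:K} and Markov's inequality,
\[
\|K_j\|_q\le(\log n)\,n^{-\gamma(q-\fp)/q}e^{-\phi(q)j/q}\,,\qquad\|K_j\|_2\le(\log n)\,e^{-\phi(2)j/2}\,.
\]
Apply Lemma \ref{lem:Lq} to each $g_j$, conditionally on the past at time $j$, with $u=s-j$ and $A=\log^2n$. We obtain that w.h.p.
\[
n\|E\|_q\le C(\log n)^7\Big(n^{1-\gamma(q-\fp)/q}e^{-\phi(q)s/q}+n^{\frac12+\frac1q}e^{-\phi(2)s/2}\Big)\,.
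\]
The right side tends to $0$ by \eqref{eq:small}.

\smallskip\noindent\emph{Step 4: return to discrete time.}
The variable $N_s$ has mean $t-n^{3/4}/2$ and variance $O(n\log n)$. So w.h.p.\ $0\le t-N_s\le n^{3/4}$. Given the construction so far, the factors of $R'=R_{N_s+1}\cdots R_t$ are i.i.d.\ copies of $R_1$. Since $\delta<1/4$, w.h.p.\ none of these updates touches the support of $L$. In that case, as in \eqref{eq:decomp},
\[
D_t=L-\|L\|_1\,\xi_t+\overline{ER'}\,.
\]
Every vector $g$ satisfies $\E\|gR_1\|_q^q\le(1+C/n)\|g\|_q^q$. Hence $\|\overline{ER'}\|_\infty\le2\|ER'\|_q=o_\P(1/n)$. Finally, \eqref{eq:moment} gives $M_s(\eta_0)=O_\P(e^{-\fv s})$, and $e^{-\fv s}=n^{-1+o(1)}$. Thus w.h.p.\ $\|L\|_1\le n^\delta M_s(\eta_0)\le n^{-1/2}$, and $\|L\|_1\|\xi_t\|_\infty=o_\P(1/n)$ by Lemma \ref{lem:stat}.\qed

\subsection{The scale vectors}
In the rest of Section \ref{sec:tools} we consider the SRM with $X\sim{\rm Beta}(\alpha,\alpha)$. If $\xi\sim\pi$ and $a$ is a deterministic vector with $\av a=0$, the Dirichlet covariance formula gives
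\begin{equation}\label{eq:cov}
\E\av{a,\xi}=0\,,\quad\E[\xi(y)\av{a,\xi}]=\frac{a(y)}{n(n\alpha+1)}\,,\quad\E[\av{a,\xi}^2]=\frac{\|a\|_2^2}{n(n\alpha+1)}\,.
\end{equation}

\begin{lemma}\label{lem:scales}
Let $t\sim\tx$, let $\theta_x$ be as in \eqref{eq:rep}, and put $a_x=\theta_x-1$. For large $n$ and all $x,y$,
\begin{equation}\label{eq:entry}
\E[a_x(y)^2]\le n^{-5/8}\,.
\end{equation}
Moreover, $\E|\min_y\theta_x(y)-1|\to0$.
\end{lemma}

\begin{proof}
Take $\eta_0=\delta_x$, so that $D_k=\eta_k-\xi_k$ has zero sum. Then
\[
\sum_{z\ne y}(D_k(y)+D_k(z))^2=(n-4)D_k(y)^2+\|D_k\|_2^2\,,
\]
and therefore
\[
\E[D_{k+1}(y)^2\mid D_k]=\rho\,D_k(y)^2+\frac{2\E[X^2]}{n(n-1)}\|D_k\|_2^2\,,\qquad\rho=1-\frac2n+\frac{2(n-4)\E[X^2]}{n(n-1)}\,.
\]
Subtracting the average over $y$ shows that the mean of $D_k(y)^2-\frac1n\|D_k\|_2^2$ is multiplied by $\rho$ at each step. Since $\E[X^2]\ge1/4$, we have $\rho\le1-\frac2n(1-\E[X^2])\le1-\frac3n\phi(2)$. By \eqref{eq:L2} and the first inequality in \eqref{eq:const},
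\[
n^2\,\E[D_t(y)^2]\le n^2e^{-3\phi(2)t/n}+2n\,e^{-2\phi(2)t/n}=o(n^{-5/8})\,.
\]

By \eqref{eq:rep},
\[
D_t(y)\,\big(1+\av{a_x,\xi_t}\big)=\xi_t(y)\,\big(a_x(y)-\av{a_x,\xi_t}\big)\,.
\]
Condition on $a_x$, which is independent of $\xi_t$. By \eqref{eq:cov}, the right side has mean $\alpha a_x(y)/(n\alpha+1)$. Also $1+\av{a_x,\xi_t}$ has second moment at most $1+1/\alpha$, because $\|a_x\|_2\le n$. The Cauchy--Schwarz inequality gives $a_x(y)^2\le Cn^2\,\E[D_t(y)^2\mid a_x]$, and \eqref{eq:entry} follows.

For the last claim we use the Wasserstein cutoff. Let $t_1=\lfloor3n\log n/(8\phi(2))\rfloor$. By \eqref{eq:const},
\begin{equation}\label{eq:t1}
\lim_{n\to\infty}t_1/\tent>1\,,\qquad n\,e^{-2\phi(2)(t-t_1)/n}\to0\,.
\end{equation}
Write $\omega=\omega^x_{t_1}$. By \eqref{eq:CQS}, $\omega$ can be coupled with $Y\sim{\rm Beta}(\alpha,\alpha(n-1))$ so that $\E\|\omega-Y\|_1\to0$. Since $nY$ converges in law to a positive random variable, $\|\overline\omega\|_1/\|\omega\|_1\to0$ in probability. Hence the vector $g=(1-\omega/\av\omega)_+\in[0,1]^n$ satisfies $\E\av g\to0$.

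Let $g'=gP_{t_1+1}^\top\cdots P_t^\top$. The spatial average of the SEM is a martingale, so $\E\av{g'}\to0$. By \eqref{eq:L2} and \eqref{eq:t1}, $\E\|\overline{g'}\|_2^2\to0$. Thus $\E\|g'\|_\infty\to0$. The SEM preserves order and constants, so
\[
\min_y\omega_t^x(y)\ge\av\omega\,(1-\|g'\|_\infty)\,.
\]
The ratio $r=\av{\omega^x_t}/\av\omega$ has mean $1$ and is at least $1-\|g'\|_\infty$. So $\E|r-1|=2\E(1-r)_+\to0$. It follows that $\min_y\theta_x(y)$, which lies in $[0,1]$, tends to $1$ in probability and in mean.
\end{proof}

\subsection{Two total variation estimates}
The first estimate replaces the sum in \eqref{eq:rep} by a single term.

\begin{lemma}\label{lem:linear}
For each $n$, let $m\in\Delta$ and $\theta_x=1+a_x\in\R_+^n$, $1\le x\le n$, be deterministic, with $\av{a_x}=0$. Put $\theta=1+a=\sum_xm_x\theta_x$, and assume
\begin{equation}\label{eq:good}
\min_y\theta(y)\ge\frac12\,,\qquad S:=\sum_xm_x\|a_x\|_2^2\le n^{2/5}\,,\qquad\sum_x\|a_x\|_2^2\le n^{3/2}\,.
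\end{equation}
Let $F=\sum_xm_xT_{\theta_x}$ and $\xi\sim\pi$. Then, uniformly over such data,
\[
\big\|\Law(F(\xi))-\Law(T_\theta(\xi))\big\|_{\TV}\to0\,,\qquad\|F(\xi)/\xi-\theta\|_\infty=O_\P(n^{-3/5})\,.
\]
\end{lemma}

\begin{proof}
\emph{Pointwise comparison.}
Put $\kappa_x=\av{a_x,\xi}$ and $\kappa=(\sum_xm_x\kappa_x^2)^{1/2}$. By \eqref{eq:cov} and \eqref{eq:good}, $\kappa=O_\P(n^{-4/5})$, and w.h.p.\ $\max_x|\kappa_x|\le1/2$. We work on this event. We have $F(\xi)=\tilde\theta\xi$, where
\[
\tilde\theta=\sum_x\tilde m_x\theta_x\,,\qquad\tilde m_x=\frac{m_x}{1+\kappa_x}\,,\qquad|\tilde m_x-m_x|\le2m_x|\kappa_x|\,.
\]
Let $\nu=\sum_x\tilde m_x$. Then $|\nu-1|\le2\kappa$, and by Cauchy--Schwarz
\[
\|\tilde\theta-\nu\theta\|_2=\Big\|\sum_x(\tilde m_x-m_x)(a_x-a)\Big\|_2\le2\kappa\sqrt S=O_\P(n^{-3/5})\,.
\]
Since $\|\theta\|_\infty\le1+\sqrt S$, the second assertion follows. Moreover $T_\theta^{-1}F(\xi)=T_r(\xi)$, where $r=\tilde\theta/(\nu\theta)$ satisfies $\|r-1\|_2=O_\P(n^{-3/5})$.

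Parametrize the interior of $\Delta$ by $u(y)=\log(\xi(y)/\xi(n))$, $y<n$, and put $u(n)=0$. In these coordinates $\pi$ has a density $h$ proportional to $\prod_{y\le n}\xi(y)^\alpha$, and $T_\theta$ is a translation. So $T_\theta(\xi)$ has density $h\circ T_\theta^{-1}$. Since $\|r-1\|_1\le\sqrt n\|r-1\|_2$ and $\|\xi\|_2=O_\P(n^{-1/2})$,
\begin{equation}\label{eq:dens}
\log\frac{h(T_\theta^{-1}F(\xi))}{h(\xi)}=\alpha\sum_y\log r(y)-\alpha n\log\big(1+\av{r-1,\xi}\big)=O_\P(n^{-1/10})\,.
\end{equation}

\emph{The Jacobian.}
Write $p_x=T_{\theta_x}(\xi)$ and $\eta=F(\xi)=\sum_xm_xp_x$. The first $n-1$ entries of $\eta$ form the gradient of the convex function
\[
\Lambda(u)=\sum_xm_x\log\sum_y\theta_x(y)e^{u(y)}\,.
\]
Its Hessian is $Q-\Sigma$, where for $y,z<n$
\[
Q_{yz}=\eta(y)\mathbf 1_{y=z}-\eta(y)\eta(z)\,,\qquad
\Sigma_{yz}=\sum_xm_x\big(p_x(y)-\eta(y)\big)\big(p_x(z)-\eta(z)\big)\,.
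\]
The matrix $Q$ is the differential of the first $n-1$ entries of $\eta$ with respect to the logarithmic coordinates of $\eta$. So in logarithmic coordinates the Jacobian of $F$ is $J=\det(I-Q^{-1}\Sigma)$. Since $0\le\Sigma\le Q$, the eigenvalues of $Q^{-1}\Sigma$ lie in $[0,1]$. Also $(Q^{-1})_{yz}=\mathbf 1_{y=z}/\eta(y)+1/\eta(n)$. Hence
\[
1-J\le{\rm tr}(Q^{-1}\Sigma)=\sum_{x,y\le n}m_x\frac{(p_x(y)-\eta(y))^2}{\eta(y)}\le\sum_{x,y\le n}m_x\frac{(p_x(y)-\xi(y))^2}{\eta(y)}\,,
\]
where the last step uses that $\eta(y)$ is the mean of $p_x(y)$ under $m$. Now $\eta(y)\ge\xi(y)/3$ and $p_x(y)-\xi(y)=\xi(y)(a_x(y)-\kappa_x)/(1+\kappa_x)$. As $\kappa_x$ is the mean of $a_x$ under $\xi$,
\begin{equation}\label{eq:jac}
1-J\le12\sum_{x,y}m_x\,\xi(y)\,a_x(y)^2=O_\P(S/n)=o_\P(1)\,.
\end{equation}

\emph{Change of variables.}
The map $F$ is injective on $\{J>0\}$. Indeed, if $\nabla\Lambda$ takes the same value at two distinct points, then $\Lambda$ is affine on the segment joining them, so its Hessian is singular at both.

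Fix $\eps\in(0,1)$ and let $\mathcal G$ be the set where $J\cdot(h\circ T_\theta^{-1}\circ F)>(1-\eps)h$. Then $\mathcal G\subset\{J>0\}$, and $\pi(\mathcal G)\to1$ by \eqref{eq:dens} and \eqref{eq:jac}. For every Borel set $\mathcal A$,
\begin{align*}
\P(T_\theta(\xi)\in\mathcal A)&\ge\int_{\mathcal A\cap F(\mathcal G)}h\circ T_\theta^{-1}\,du=\int_{\mathcal G\cap F^{-1}(\mathcal A)}J\cdot(h\circ T_\theta^{-1}\circ F)\,du\\
&\ge\P(F(\xi)\in\mathcal A)-\eps-\pi(\mathcal G^c)\,.
\end{align*}
This proves the first assertion.
\end{proof}

The second estimate shows that randomly placed scales are visible only through the largest value they produce.

\begin{lemma}\label{lem:hide}
Fix $\eps\in(0,1)$. Let $n/2\le k\le n$, let $b\in[-1/2,\infty)^k$ be deterministic, and put $H=\{y:b(y)>1/2\}$. Assume
\[
\|b\|_2^2\le2n^{2/5}\,,\qquad\Big|\sum_yb(y)\Big|\le n^{2/5}\,,\qquad|H|\le n^{\eps/3}\,.
\]
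Let $G$ be a vector of $k$ i.i.d.\ ${\rm Gamma}(\alpha,1)$ variables, and $\sigma$ an independent uniform permutation. Then, uniformly over such data,
\[
\big\|\Law((1+b\circ\sigma)G)-\Law(G)\big\|_{\TV}\le\P\Big(\max_{y\in H}(1+b(y))G(y)>(1-\eps)\log n\Big)+o(1)\,.
\]
\end{lemma}

\begin{proof}
The first law is that of a uniform rearrangement of the independent variables $Y(y)=(1+b(y))G(y)$. With respect to ${\rm Gamma}(\alpha,1)$, the variable $Y(y)$ has density
\[
\ell_y(u)=(1+b(y))^{-\alpha}\exp\Big(\frac{b(y)}{1+b(y)}\,u\Big)\,.
\]
We use twice that a law whose density has second moment $1+o(1)$ is at total variation distance $o(1)$ from the reference law.

\emph{Small scales.}
Condition on the positions and values of the entries indexed by $H$. The other $k'=k-|H|$ entries are uniformly rearranged. For $y,z\notin H$, a Gamma integral gives $\E[\ell_y(G(1))\ell_z(G(1))]=(1-b(y)b(z))^{-\alpha}$. So the joint density of these entries has second moment
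\[
I=\E\prod_{y\notin H}\big(1-b(y)b(\tau y)\big)^{-\alpha}\,,
\]
where $\tau$ is a uniform permutation of $H^c$.

The variables $b(\tau y)$ are negatively associated \cite[Theorem 2.11]{JP}. Hence, for nonnegative functions $f_y$ that are all non-decreasing or all non-increasing, $\E\prod_yf_y(b(\tau y))\le\prod_y\E f_y(b(\tau y))$. Separate the factors with $b(y)\ge0$ from the others by Cauchy--Schwarz, and apply this inequality to both groups. Since $(1-z)^{-2\alpha}\le1+2\alpha z+Cz^2$ for $|z|\le1/4$, we get
\[
I\le\prod_{y\notin H}\Big(\E\big(1-b(y)b(\tau y)\big)^{-2\alpha}\Big)^{1/2}
\le\exp\bigg(\frac\alpha{k'}\Big(\sum_{y\notin H}b(y)\Big)^2+\frac C{k'}\|b\|_2^4\bigg)\,.
\]
Here $|\sum_{y\notin H}b(y)|\le n^{2/5}+2\|b\|_2^2\le5n^{2/5}$, so $I\le1+O(n^{-1/5})$. At a cost $o(1)$, we may therefore replace $Y(y)$ by $G(y)$ for all $y\notin H$.

\emph{Large scales.}
Let $\lambda=(1-\eps)\log n$. Conditioning on $\max_{y\in H}Y(y)\le\lambda$ costs at most the probability in the statement. After conditioning, the variables $Y(y)$, $y\in H$, are independent, with densities $\hat\ell_y$ proportional to $\ell_y\mathbf 1_{[0,\lambda]}$. On $[0,\lambda]$ the ratio $\ell_y/\ell_y(0)$ lies in $[1,e^\lambda]$. So $\hat\ell_y\le e^\lambda/\P(G(1)\le\lambda)\le2e^\lambda$ for large $n$.

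The density of the rearranged vector is the average of $\prod_{y\in H}\hat\ell_y(u_{\iota(y)})$ over all injections $\iota:H\to\{1,\dots,k\}$. Let $H',H''$ be independent uniform subsets of size $|H|$. The second moment of this density is at most
\[
\E\big[(2e^\lambda)^{|H'\cap H''|}\big]\le\sum_{j\ge0}(2e^\lambda)^j\binom{|H|}j\Big(\frac{|H|}k\Big)^j\le\exp\Big(\frac{2e^\lambda|H|^2}k\Big)\le\exp\big(4n^{-\eps/3}\big)\,.
\]
This tends to $1$, which completes the proof.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

In Sections \ref{sec:lower} and \ref{sec:upper} we consider the Beta SRM, with $t\sim\tx$, $s=2t/n-n^{-1/4}$ and $\eps\in(0,1/2)$. Let $\Gamma\sim{\rm Gamma}(n\alpha,1)$ be independent of everything else, and put $G=\Gamma\xi_t$. The entries of $G$ are i.i.d.\ ${\rm Gamma}(\alpha,1)$, and $G$ is independent of the family $(\theta_x)$ in \eqref{eq:rep}. Also $\Gamma/(\alpha n)\to1$ in probability.

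\subsection{The lower bound}\label{sec:lower}
Let $\mathcal A=\{\eta:\alpha n\|\eta\|_\infty>(1+\eps)\log n\}$. Since $n\,\P(G(1)>(1+\eps/2)\log n)\to0$, we have $\pi(\mathcal A)\to0$. On the other hand $\eta_t\ge D_t$, so Proposition \ref{prop:piles} gives $\|\eta_t\|_\infty\ge M_s(\eta_0)-o_\P(1/n)$. The inequality $d(\eta_0,t)\ge\P(\eta_t\in\mathcal A)-\pi(\mathcal A)$ now yields \eqref{eq:LB}.

\subsection{The upper bound}\label{sec:upper}
Write $m_x=\eta_0(x)$, $a_x=\theta_x-1$ and $\theta=1+a=\sum_xm_x\theta_x$.

\smallskip\noindent\emph{Step 1: reduction to Gamma variables.}
The law of $\min_y\theta_x(y)$ does not depend on $x$, and $\min_y\theta(y)\ge\sum_xm_x\min_y\theta_x(y)$. So Lemma \ref{lem:scales} gives $\min_y\theta(y)\ge3/4$ w.h.p. It also gives $\E\|a_x\|_2^2\le n^{3/8}$. Hence \eqref{eq:good} holds w.h.p. Apply Lemma \ref{lem:linear} conditionally on $(\theta_x)$. Since $T_\theta(\xi_t)$ and $\xi_t$ are the normalizations of $\theta G$ and $G$,
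\begin{equation}\label{eq:step1}
d(\eta_0,t)\le\|\Law(\theta G)-\Law(G)\|_{\TV}+o(1)\,.
\end{equation}
Moreover $\Gamma D_t-aG=(\eta_t/\xi_t-\theta)G$, and $\|G\|_\infty=O_\P(\log n)$. The second assertion of Lemma \ref{lem:linear} thus gives $\|\Gamma D_t-aG\|_\infty=o_\P(1)$. For any $\delta\in(0,1/4)$, with $L$ as in Proposition \ref{prop:piles}, we conclude that
\begin{equation}\label{eq:link}
\|aG-\Gamma L\|_\infty=o_\P(1)\,,\qquad\max_ya(y)G(y)=\Gamma M_s(\eta_0)+o_\P(1)\,.
\end{equation}

\smallskip\noindent\emph{Step 2: few scales are large.}
Let $H_0=\{y:a(y)>1/4\}$. By \eqref{eq:link}, w.h.p.\ every $y\in H_0$ with $G(y)>1$ lies in the support of $L$, so there are at most $n^\delta$ such sites. Given $a$, their number is binomial with parameters $|H_0|$ and $\P(G(1)>1)$. It follows that $|H_0|\le n^{2\delta}$ w.h.p. A union bound, again using the independence of $G$ and $H_0$, gives $\max_{y\in H_0}G(y)\le3\delta\log n$ w.h.p. Since $\delta$ is arbitrary,
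\begin{equation}\label{eq:H0}
|H_0|\le n^{\eps/3}\ \text{ w.h.p.}\,,\qquad\max_{y\in H_0}G(y)=o_\P(\log n)\,.
\end{equation}
Maxima over the empty set are understood to be $0$.

\smallskip\noindent\emph{Step 3: symmetrization.}
Let $B=\{x:m_x>n^{-1/2}\}$, so that $|B|\le n^{1/2}$. Let $m'\in\Delta$ agree with $m$ on $B$ and be constant on $B^c$. Then $\|m-m'\|_2^2\le\sum_{x\notin B}m_x^2\le n^{-1/2}$. Define
\[
a'=\sum_xm'_xa_x\,,\qquad b=a'\,\mathbf 1_{B^c}\,.
\]
The law of the array $(a_x(y))$ is invariant under applying the same permutation to both indices. So the law of $b$ is invariant under permutations of $B^c$. The same symmetry and $\sum_x(m_x-m'_x)=0$ give
\[
\E\|a-a'\|_2^2=\|m-m'\|_2^2\,\big(\E\|a_1\|_2^2-\E\av{a_1,a_2}\big)\le2n^{-1/8}\,.
\]
By \eqref{eq:entry} and convexity, $\E\|a'-b\|_2^2\le|B|\,n^{-5/8}\le n^{-1/8}$. Thus $\|a-b\|_2=o_\P(1)$.

Put $r=(1+b)/\theta$. Then $\|r-1\|_2=o_\P(1)$, because $\theta\ge3/4$ w.h.p. Given $(\theta_x)$, the relative entropy of the law of $(1+b)G$ with respect to that of $\theta G$ is $\alpha\sum_y(r(y)-1-\log r(y))=o_\P(1)$. By Pinsker's inequality,
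\begin{equation}\label{eq:step3}
\|\Law(\theta G)-\Law((1+b)G)\|_{\TV}\to0\,.
\end{equation}

\smallskip\noindent\emph{Step 4: conclusion.}
W.h.p.\ we have $b\ge-1/2$, $\|b\|_2^2\le2n^{2/5}$ and $H:=\{y:b(y)>1/2\}\subset H_0$. Since $\av{a'}=0$, we also have $|\sum_yb(y)|\le|B|^{1/2}\|a'-b\|_2\le n^{1/4}$ w.h.p. In view of \eqref{eq:H0}, the restriction of $b$ to $B^c$ satisfies the hypotheses of Lemma \ref{lem:hide} w.h.p.

An independent uniform permutation of $B^c$ does not change the law of $b$, and on $B$ the vector $(1+b)G$ equals $G$. We apply Lemma \ref{lem:hide} conditionally on $b$, and combine it with \eqref{eq:step1} and \eqref{eq:step3}:
\[
d(\eta_0,t)\le\P\Big(\max_{y\in H}(1+b(y))G(y)>(1-\eps)\log n\Big)+o(1)\,.
\]
W.h.p.\ $1+b\le a+2$. By \eqref{eq:link} and \eqref{eq:H0}, the maximum above is then at most $\Gamma M_s(\eta_0)+o_\P(\log n)$. Since $\Gamma/(\alpha n)\to1$ in probability, this proves \eqref{eq:UB}.

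\subsection{Proof of Theorem \ref{thm:TV} and Corollary \ref{cor:Kac}}
Take $t=\tmix+\beta\tw$. By \eqref{eq:LB}, \eqref{eq:UB} and \eqref{eq:prod},
\[
\Psi\big(\eta_0,\beta+\log(1+2\eps)\big)-o(1)\le d(\eta_0,t)\le\Psi\big(\eta_0,\beta+\log(1-2\eps)\big)+o(1)\,.
\]
Letting $\eps\to0$ and using \eqref{eq:equi} proves \eqref{eq:main}.

Since $w(0)=1$, the supremum of $\Psi(\cdot,\beta)$ over $\Delta$ increases with $n$ to $\Psi_*(\beta)$. So $d(t)\to\Psi_*(\beta)$. Continuity follows from \eqref{eq:equi}. By \eqref{eq:tail},
\[
1-w(\fc\,e^{-\beta})\le\Psi_*(\beta)\le Ce^{-2\beta}\,.
\]
Together with $Z>0$, this gives the limits as $\beta\to\pm\infty$.

It remains to compare the two profiles. The function $g(\lambda)=-\log\E[e^{-C_*\lambda Z}]$ is concave, and by (F3), $g(\lambda)\sim C_*\lambda\log(1/\lambda)$ as $\lambda\downarrow0$. So for small $\lambda$,
\[
\lambda g'(\lambda)\ge g(2\lambda)-g(\lambda)\ge g(\lambda)/\fp\,.
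\]
Hence $-z^{-1}\log w(z)=g(z^\fp)/z$ is non-decreasing on some interval $(0,z_0]$. For $z\le z_0$ this gives $w(z\eta_0(x))\ge w(z)^{\eta_0(x)}$, and thus $\prod_xw(z\eta_0(x))\ge w(z)$. The profiles therefore agree when $\fc\,e^{-\beta}\le z_0$. This completes the proof of Theorem \ref{thm:TV}.

In Kac's walk, the updated pair is uniform on a circle. Its squares therefore follow the SRM rule with $\alpha=1/2$, and its signs can be generated by fair coins independent of the squares and of the past. Squaring maps the uniform measure to $\pi$, so the distance of the walk from equilibrium is at least $d(\eta_0,t)$, where $\eta_0(x)=u(x)^2$.

Conversely, take square roots and attach independent fair signs. This maps $\pi$ to the uniform measure, and it reproduces the walk from $\eta_t$ on the event that every site has been updated. So the distance is at most $d(\eta_0,t)+ne^{-2t/n}$. The last term vanishes because $\fv<1$, and Corollary \ref{cor:Kac} follows.\qed

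\subsection{Proof of Theorem \ref{thm:univ}}
\emph{Monotonicity.}
For the SRM and the GAM, the chain stays in $\Delta$ and the limit law does not depend on $\eta_0$. Convexity of the transport cost gives $U(\eta_0,t+1)\le\E[U(\eta_1,t)]\le U(t)$. For the SEM, an update fixes $\eta_\infty$ and does not increase the supremum norm, so $U(\eta_0,t+1)\le U(\eta_0,t)$.

\emph{Lower bound.}
Let $t=\tx-\frac3\fv n\log\log n$ and $s=2t/n-n^{-1/4}$, so that $ne^{-\fv s}\sim\log^6n$. Take $\eta_0$ uniform on $\lfloor\log n\rfloor$ sites. By \eqref{eq:branch} and \eqref{eq:rough}, w.h.p.
\[
nM_s(\eta_0)\ge\frac{ne^{-\fv s}}{s\log n}\ge c\log^4n\,.
\]
Since $\eta_t\ge D_t$, Proposition \ref{prop:piles} gives $n\|\eta_t\|_\infty\ge c\log^4n-1$ w.h.p. On the other hand, $n\|\eta_\infty\|_\infty\le3\log^3n$ w.h.p. This is Lemma \ref{lem:stat} for the SRM, it is trivial for the GAM, and for the SEM it follows from $\E[nY]=1$. So under any coupling $n\|\eta_t-\eta_\infty\|_\infty\ge1$ w.h.p., and $U(\eta_0,t)\to1$. For the SRM, a maximal coupling shows that $U\le d$.

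\emph{Upper bound.}
Let $t=\tx$, so that $ne^{-\fv s}\to1$. For any $\eta_0$, \eqref{eq:branch} and \eqref{eq:rough} give $n\,\E[M_s(\eta_0)]\le n\,\E[M_s]\to0$. By Proposition \ref{prop:piles}, $n\|D_t\|_\infty\to0$ in probability. For the SRM and the GAM this concludes the proof, since $\xi_t$ has the law of $\eta_\infty$.

For the SEM, $\max_x\eta_k(x)$ is non-increasing in $k$, $\min_x\eta_k(x)$ is non-decreasing, and their difference tends to $0$ by \eqref{eq:L2}. So the trajectory converges almost surely to a constant vector, whose value $Y$ lies between $\min_x\eta_t(x)$ and $\max_x\eta_t(x)$. Hence $\|\eta_t-Y\|_\infty\le2\|D_t\|_\infty$, and again $U(\eta_0,t)\to0$.\qed

\begin{thebibliography}{99}

\bibitem{Aid} E.~A\"id\'ekon. Convergence in law of the minimum of a branching random walk. \emph{Ann. Probab.} 41 (2013), 1362--1426. arXiv:1101.1810.

\bibitem{AS} E.~A\"id\'ekon and Z.~Shi. Weak convergence for the minimal position in a branching random walk: a simple proof. \emph{Period. Math. Hungar.} 61 (2010), 43--54.

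\bibitem{CQS24} P.~Caputo, M.~Quattropani and F.~Sau. Repeated block averages: entropic time and mixing profiles. Preprint, 2024.

\bibitem{CQS} P.~Caputo, M.~Quattropani and F.~Sau. A universal cutoff phenomenon for mean-field exchange models. arXiv:2506.12816, 2025.

\bibitem{CDSZ} S.~Chatterjee, P.~Diaconis, A.~Sly and L.~Zhang. A phase transition for repeated averages. \emph{Ann. Probab.} 50 (2022), 1--17.

\bibitem{CL} Q.~Chen, J.~Liu, M.~Qin, L.~J.~Schulman, F.~Song, P.~Yao and M.~Zhao. A tale of two walks: from Kac to KMP and back. arXiv:2609.38044, 2026.

\bibitem{DFG} A.~De~Masi, P.~A.~Ferrari and D.~Gabrielli. Hidden temperature in the KMP model. \emph{J. Stat. Phys.} 191 (2024).

\bibitem{DJ} D.~Donoho and J.~Jin. Higher criticism for detecting sparse heterogeneous mixtures. \emph{Ann. Statist.} 32 (2004), 962--994.

\bibitem{GRT} C.~Giardin\`a, F.~Redig and B.~van Tol. Intertwining and propagation of mixtures for generalized KMP models and harmonic models. \emph{J. Stat. Phys.} 192 (2025).

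\bibitem{JM} V.~Jain and C.~Mizgerd. Total variation cutoff for Kac's walk on the sphere. arXiv:2607.13401, 2026.

\bibitem{JP} K.~Joag-Dev and F.~Proschan. Negative association of random variables with applications. \emph{Ann. Statist.} 11 (1983), 286--295.

\bibitem{Kac} M.~Kac. Foundations of kinetic theory. In \emph{Proc. Third Berkeley Symp. Math. Statist. Probab.}, vol.~III (1956), 171--197.

\bibitem{KMP} C.~Kipnis, C.~Marchioro and E.~Presutti. Heat flow in an exactly solvable model. \emph{J. Stat. Phys.} 27 (1982), 65--74.

\bibitem{PS} N.~S.~Pillai and A.~Smith. Kac's walk on $n$-sphere mixes in $n\log n$ steps. \emph{Ann. Appl. Probab.} 27 (2017), 631--650.

\bibitem{Smi} A.~Smith. A Gibbs sampler on the $n$-simplex. \emph{Ann. Appl. Probab.} 24 (2014), 114--130.

\bibitem{YZ} D.~Yao and L.~Zhang. Repeated averaging on random $d$-regular graphs. arXiv:2609.25729, 2026.

\end{thebibliography}

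\end{document}
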